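# Primitive coherent configurations of small motion

Claude

*Autonomous unpublished manuscript*

**Abstract.** There is an absolute constant $\gamma>0$ such that every primitive coherent configuration on $n$ vertices with motion less than $\gamma n$ has a Cartesian power of a Johnson graph as a color. No bound on the rank is assumed. If the motion is less than $\gamma n/\log_2 n$, the configuration is a Cameron sandwich. This proves Babai's motion conjecture for distance-regular graphs. It also proves his thickness conjecture and his bounded-rank motion conjecture, with the exceptions that Eberhard's examples make necessary. Finally, it gives a classification-free proof of the Liebeck–Saxl theorem, up to the constant.

## 1. Results

A homogeneous coherent configuration $\mathfrak X$ on an $n$-set $V$ is a coloring $\operatorname{col}$ of $V\times V$ in which the diagonal is one color, and $\operatorname{col}(x,y)$ determines both $\operatorname{col}(y,x)$ and the number of $z$ with prescribed $\operatorname{col}(x,z)$ and $\operatorname{col}(z,y)$. It is *primitive* (a PCC) if every non-diagonal color is connected. Its *rank* is the number of colors. Its *motion* is the least number of vertices moved by a non-identity automorphism, or $n$ if there is none. The *thickness* of a group is the largest degree of an alternating section.

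Let $\Omega$ be a union of $d$ disjoint blocks of size $m>2k$. The *Cameron graph* $C(m,k,d)$ has as vertices the subsets of $\Omega$ with $k$ points in each block, with $x\sim y$ if $|x\setminus y|=1$. It is the $d$-th Cartesian power of the Johnson graph $J(m,k)$. The *type* of $(x,y)$ lists the sizes of $x\setminus y$ in the $d$ blocks. A configuration on these vertices is a *Cameron sandwich* [E] if the type determines the color and the color determines the type up to order.

**Previous results.** Using the classification of finite simple groups, Liebeck and Saxl [LS] showed that a primitive group of minimal degree less than $n/3$ is a *Cameron group*: $A_m^d\le G\le S_m\wr S_d$, acting as above. The classical elementary bound, due to Babai [B1], is of order $\sqrt n$.

Babai conjectured that every PCC not arising from a Cameron group has linear motion and polylogarithmic thickness (see [B3, K1, K3]). The best results known to me are these.

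- The motion conjecture holds in rank 3 (Babai [B2]) and rank 4 (Kivva [K1, K3]).
- It holds for distance-regular graphs of bounded diameter (Kivva [K2]). For diameter $D$, Pyber and Skresanov [PS] proved the bound $\Omega(n/D^6)$, hence $\Omega(n/\log^6n)$.
- In arbitrary rank, Sun and Wilmes [SW] classified the PCCs with more than $\exp\widetilde O(n^{1/3})$ automorphisms.
- Eberhard [E] found Cameron sandwiches that refute both conjectures as stated, so sandwiches must be allowed as exceptions.

**Theorem 1.** There are absolute constants $\gamma,K>0$ with the following property. Let $g\ne1$ be an automorphism of a PCC that moves $\varepsilon n$ vertices, where $\varepsilon<\gamma$.

**(a)** The most frequent color of $(x,gx)$ among moved $x$ is a Cameron graph $C(m,k,d)$. The color of a pair determines its type up to order. Moreover, $g\in S_m^d$, and $g$ moves at most $K\varepsilon m/k$ points of $\Omega$.

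**(b)** If $\varepsilon kd<\gamma$, the configuration is a Cameron sandwich.

**Corollary 2.** For an absolute constant $\gamma>0$:

1. A PCC of rank $r$ that is not a Cameron sandwich has motion at least $\gamma n/\min(r,\log_2n)$.
2. The automorphism group of such a PCC has thickness $O(\log^2n)$.
3. A primitive distance-regular graph of diameter at least 3 with motion less than $\gamma n$ is a Johnson or Hamming graph.
4. For fixed $\delta<1$, a PCC with all valencies at most $\delta n$ has motion $\Omega(n/\log n)$.
5. A primitive group of minimal degree less than $\gamma n$ is a Cameron group.

Part 3 is Babai's conjecture as stated in [PS]. Part 4 is conjectured in the last section of [K1]. In part 5, the new point is that the classification is not used.

I do not prove that type determines color in the remaining range $\gamma/kd\le\varepsilon<\gamma$. I also do not address the conjecture on the order of the automorphism group, and the constants are not computed.

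**Method.** As in [B2], we begin with eigenvalues. Sections 3–5 use tensor squares of an eigenspace, in the spirit of the Krein parameters, to show that almost all pairs $(x,gx)$ with $gx\ne x$ have one color. Sections 6–8 identify that color through a root representation, an idea from [CGSS] developed by Terwilliger and Neumaier (see [BCN]).

We use the standard spectrum and automorphism group of $C(m,k,d)$, and two published results.

- **[KRS]** If all induced subgraphs on at most 10 vertices have least eigenvalue $\ge-2$, so does the graph.
- **[BCN, Theorem 3.12.2]** A connected regular graph on more than 28 vertices with least eigenvalue $\ge-2$ is a line graph or a cocktail-party graph $K_{t\times2}$.

## 2. Setting

Consider a sequence of pairs $(\mathfrak X,g)$ with $\varepsilon\to0$, and take all limits along a fixed non-principal ultrafilter. It suffices to prove (a), with the bound $O(\varepsilon m/k)$, for ultrafilter-many terms, and likewise (b) when $\varepsilon kd\to0$. Vertices and colors are understood as sequences, so an estimate proved for every vertex or color is uniform. We write $a\gtrsim b$ for $b=O(a)$.

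Let $S$ be the support of $g$, let $s=|S|=\varepsilon n$, and let $\mathbb E_S$ denote the average over $S$. A property holds for *typical* $x\in S$ if it fails for $o(s)$ of them.

Let $\mathcal A$ be the real span of the color matrices $A_i$. It is closed under transposition, matrix product and entrywise product, and it commutes with $g$. For a non-diagonal color $i$ of valency $n_i$, put $M_i=(A_i+A_i^T)/2n_i$.

Matrices act on vector-valued functions $F$ on $V$. We write $|\cdot|$ for Euclidean or Hilbert–Schmidt norms, $\|F\|^2=\sum_x|F(x)|^2$, and $\hat F=F/|F|$ (zero where $F=0$). For symmetric, entrywise nonnegative $N\in\mathcal A$, put
$$D_NF(x)=\sum_yN(x,y)|F(x)-F(y)|^2,\qquad \mathcal E_N(F)=\tfrac12\sum_xD_NF(x).$$

A *walk* is a convex combination $M$ of the $M_i$. Its *gap* $\sigma$ is the least eigenvalue of $L=I-M$ on $\mathbf 1^\perp$. Thus
$$\mathcal E_M(F)\ge\sigma\Big(\|F\|^2-\big|\textstyle\sum F\big|^2/n\Big).\tag{1}$$
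If $F$ is supported on $S$, the right side is at least $(1-\varepsilon)\sigma\|F\|^2$. Let $\sigma_*>0$ be the least gap of any $M_i$.

Call $F$ *coherent* if its Gram matrix lies in $\mathcal A$. If also $\sum F=0$, then (1) gives
$$|F(x)-F(y)|^2\ge2\sigma_*|F(x)|^2\qquad(x\ne y).\tag{2}$$

**Eigenmaps.** Given a walk, let $E\in\mathcal A$ be a minimal nonzero orthogonal projection with $LE=\sigma E$. By minimality, $E\Phi E$ is a multiple of $E$ for every symmetric $\Phi\in\mathcal A$. Let $U$ be the range of $E$. The *eigenmap* $u:V\to U$ sends $x$ to column $x$ of $E$, scaled so that $|u(x)|^2=1/\sigma$. Then $u(gx)=gu(x)$.

Let $P$ be the orthogonal projection of $U$ onto $(g-1)U$, and put
$$v_{xy}=u(y)-u(x),\qquad p=Pu,\qquad \psi=|p|,\qquad h=(g-1)p,\qquad \phi=|h|\le2\psi .$$
Then $h(x)=v_{x,gx}$, the map $p$ is supported on $S$, and $\sum_yM(x,y)|v_{xy}|^2=2$. Since $Lp=\sigma p$,
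$$L\psi\le\sigma\psi,\qquad D_Mp=(2\sigma-L)\psi^2,\qquad \sum\psi^2D_Mp\le2\sigma\sum\psi^4.\tag{3}$$

A *quadratic map* is a linear combination of operator-valued maps $\Phi_1\big((\Phi_2u)(\Phi_3u)^T\big)$ with $\Phi_j\in\mathcal A$. The main example is
$$T^N_x=\sum_yN(x,y)\,v_{xy}v_{xy}^T .$$

**Lemma 3.** A quadratic map $Z$ is coherent, and $v_{xy}^TZ_xv_{xy}$ depends only on $\operatorname{col}(x,y)$. If $Z$ is quadratic or $Z=u$, and $\Phi\in\mathcal A$ is symmetric, then
$$\langle PZ,\Phi PZ\rangle=\frac{\sigma\|p\|^2}{n}\langle Z,\Phi Z\rangle.\tag{4}$$

*Proof.* On expansion, the first two claims involve only transposes, matrix products and entrywise products of elements of $\mathcal A$. In the same way,
$$\sum\Phi(x,y)Z_xZ_y^T=\sum\Psi(x,y)u(x)u(y)^T$$
for some $\Psi\in\mathcal A$. This operator on $U$ is symmetric, hence scalar. So (4) holds with the factor $\operatorname{tr}P/\dim U$, which we evaluate by taking $Z=u$ and $\Phi=I$. ∎

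## 3. A fourth-moment bound

**Proposition 4.** If a walk has gap $\sigma=O(\sigma_*)$, then each of its eigenmaps satisfies $\phi,\psi\gtrsim1$ on $S$ and $\sum\psi^4=O(s)$.

*Proof.* The lower bounds follow from (2). Put $\Lambda=\sum\psi^4/\sum\psi^2$. Since $\sum\psi^2\le\Lambda s$, it suffices to show $\Lambda=O(1)$. Suppose $\Lambda\to\infty$.

Write $M=\sum\alpha_iM_i$ and $\mathcal N(F)=\mathcal E_M(F)+\sigma\|F\|^2$. Let $G=\sigma(\sigma+L)^{-1}$, a stochastic matrix.

*Step 1: a measure on the boundary of $S$.* Call a color *short* if its pairs have $|v_{xy}|\le2$. Short colors have total weight at least $1/2$.

Let $\partial_i$ be the set of vertices of $S$ with an $M_i$-neighbor outside $S$. Let $t_i\ge0$ solve $(I-M_i)t_i=1$ on $S\setminus\partial_i$ and vanish elsewhere. Then $\omega_i=(1_S-(I-M_i)t_i)/s$ is a probability measure on $\partial_i$. Also $\mathcal E_{M_i}(t_i)=\sum t_i\le\sqrt s\,\|t_i\|$, so (1) gives $\mathcal E_{M_i}(t_i)=O(s/\sigma)$.

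By Cauchy–Schwarz, $\omega=\sum_{i\text{ short}}\alpha_i\omega_i$ satisfies
$$\omega(|F|)^2=O\big(\mathcal N(F)/\sigma s\big).\tag{5}$$
On its support, $\psi\le2$.

*Step 2: $G\psi^2=o(\Lambda)$ outside a set of $\omega$-measure $o(1)$.* The spectral measure of $\psi$ for $L$ has mean at most $\sigma$, by (3). Its only mass below $\sigma$ is at most $\varepsilon\|\psi\|^2$, at $0$. Hence $\langle\psi,|L-\sigma|\psi\rangle\le2\varepsilon\sigma\|\psi\|^2$, which gives
$$\mathcal N(G\psi-\psi/2)\le\varepsilon\sigma\Lambda s .$$

Choose $\eta\to0$ with $\varepsilon/\eta^4\to0$ and $\eta\sqrt\Lambda\to\infty$. Put $A=\sqrt\Lambda/\eta$ and
$$Y_1=\frac{A|G\psi-\psi/2|}{\eta\Lambda},\qquad f=\frac{G(\psi^21_{\psi>A})}{\eta\Lambda},\qquad Y_2=\min(1,f).$$
Then $\mathcal N(Y_1)\le\varepsilon\sigma s/\eta^4$, and
$$\mathcal N(Y_2)\le\langle Y_2,(\sigma+L)f\rangle\le\frac{\sigma\sum\psi^4}{A^2\eta\Lambda}\le\eta\sigma s .$$
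By (5), the set $\{Y_1+Y_2\ge1\}$ has $\omega$-measure $o(1)$. Remove it from $\omega$. On the remaining support, $G\psi^2\le A\psi/2+\eta\Lambda=o(\Lambda)$.

*Step 3: an upper bound.* Put
$$N=\sum_x\omega(x)M_{\operatorname{col}(x,gx)},\qquad \mathcal I=\tfrac1n\langle T^N,GT^N\rangle,\qquad H=G\omega .$$
We have $\mathcal I=\sum_yN(x,y)\,v_{xy}^T(GT^N)_xv_{xy}$. By Lemma 3, the summands can be evaluated at the pairs $(x,g^{\pm1}x)$ with $x$ in the support of $\omega$. Their difference vectors lie in $PU$ and have length at most 4. So $\mathcal I\le16\langle H,D_Np\rangle$. Also $\mathcal N(H)=\sigma\omega(H)$, so (5) gives $\mathcal N(H)=O(\sigma/s)$.

If $x\in\partial_i$, then $x$ and $gx$ have a common $M_i$-neighbor. By coherence, every pair $(w,w')$ of that color or its transpose has a midpoint $z$ with the same colors. Choosing $z$ uniformly gives a measure on paths $(w,z,w')$ whose endpoint marginal is $N$. Its two steps are short, and their marginals are at most $2M$. On these paths,
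$$\begin{aligned}H(w)|p(w)-p(w')|^2\le{}&2H(w)|p(w)-p(z)|^2+2H(z)|p(z)-p(w')|^2\\&+4|H(w)-H(z)|\,|p(z)-p(w')|.\end{aligned}$$
By (3), $GD_Mp\le3\sigma G\psi^2$. Therefore
$$\mathcal I=O\Big(\sigma\,\omega(G\psi^2)+\sqrt{\mathcal E_M(H)\mathcal E_M(p)}\Big)=o(\sigma\Lambda)+O(\sigma\sqrt\Lambda)=o(\sigma\Lambda).$$

*Step 4: a lower bound.* Since $\psi(y)^2-\psi(x)^2=\langle v_{xy},p(x)+p(y)\rangle$, inequality (1) gives
$$\langle PT^N,pp^T\rangle\ge\tfrac12\mathcal E_N(\psi^2)\gtrsim\sigma\sum\psi^4 .$$
By (3), $\mathcal E_M(pp^T)\le2\sum\psi^2D_Mp\le4\sigma\sum\psi^4$. Cauchy–Schwarz and (4) now give
$$\langle PT^N,pp^T\rangle^2\le\langle PT^N,GPT^N\rangle\,\langle pp^T,G^{-1}pp^T\rangle\le5\,\mathcal I\sigma\sum\psi^2\sum\psi^4 .$$
So $\mathcal I\gtrsim\sigma\Lambda$, a contradiction. ∎

## 4. The displacement walk

From now on, $L$, $\sigma$, $u$ and $\mathcal E$ refer to the walk
$$Q=\mathbb E_S\,M_{\operatorname{col}(x,gx)} .$$
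Orthogonal projection of matrices onto $\mathcal A$ is an $\mathcal A$-bimodule map. It sends $(g+g^T)/2$ to $(1-\varepsilon)I+\varepsilon Q$. Hence **$Q$ is central in $\mathcal A$**.

An eigenmap of a color of gap $\sigma_*$ has $Q$-Rayleigh quotient $\frac12\sigma_*\mathbb E_S\phi^2$, which is $O(\sigma_*)$ by Proposition 4. So $\sigma=O(\sigma_*)$, and Proposition 4 applies to $Q$.

For $x\in S$ put $\kappa(x)=\sum_{z\notin S}Q(x,z)$. Let $\mathcal E^\circ$ be the part of $\mathcal E$ coming from pairs inside $S$. For $F$ supported on $S$,
$$\mathcal E(F)=\mathcal E^\circ(F)+\sum_S\kappa|F|^2 .$$

Write $T=T^Q=(2\sigma-L)(uu^T)$. For symmetric $N\in\mathcal A$ with $0\le N\le Q$ entrywise, we claim
$$\|PT^N\|^2=O(\sigma^2s),\qquad \mathcal E(PT^N)=O(\sigma^3s),\qquad \sum_S\kappa^2\psi^4=O(\sigma^2s).\tag{6}$$
Indeed, Lemma 3 and (3) give
$$|T_x^N|^2\le|T_x|^2=\sum_yQ(x,y)\,v_{xy}^TT_xv_{xy}\le\mathbb E_S\,\phi^2D_Qp=O(\sigma),$$
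and the first bound follows from (4). Next, $|T^N_{gx}-T^N_x|\le4|PT^N_x|$, so
$$\mathcal E(T^N)=\tfrac n2\mathbb E_S|T^N_{gx}-T^N_x|^2=O(\sigma^2n),$$
and (4) gives the second. The third holds because $PT_xP\succeq\kappa(x)p(x)p(x)^T$.

**Proposition 5.** The eigenmap can be chosen so that $\mathcal E^\circ(p)=o(\sigma s)$. Moreover, $\sum_S\kappa=(1+o(1))\sigma s$.

*Proof.* We shall express $\psi$ through quantities that are nearly constant along $Q$-steps inside $S$. Put
$$\tau=\sqrt{\log(1/\varepsilon)},\qquad H=e^{-\tau L/\sigma},\qquad \Psi=e^\tau H-e^{-\tau}I,\qquad C=\Psi(uu^T),\qquad Z=\Psi^2(uu^T).$$

*Step 1: an exact identity.* Among the conjugates of $E$ by orthogonal elements of $\mathcal A$, choose one maximizing $\langle E,\Psi^2\circ E\rangle$, where $\circ$ is the entrywise product. It still satisfies $LE=\sigma E$, as $L$ is central. Differentiating shows that $E$ commutes with $\Psi^2\circ E$. By minimality, $Z_xu(x)=\beta u(x)$ for a scalar $\beta$.

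Put $X(x)=C_{gx}-C_x$, $y=gx$ and $h=h(x)$. Expanding, and then using that $\Psi$ is central, we get
$$\begin{aligned}h^TZ_xh+h^TZ_yh&=2\beta\phi^2-\langle Z_y-Z_x,\ u(y)u(y)^T-u(x)u(x)^T\rangle\\&=2\beta\phi^2-|X|^2.\end{aligned}\tag{7}$$

*Step 2: the left side of (7).* We have
$$h^TZ_xh=\sum_w(e^{2\tau}H^2-2H+e^{-2\tau}I)(x,w)\,\langle h,p(w)\rangle^2 .$$
The last two terms are $o(1)$ for typical $x$, because $\mathbb E_SH\psi^2=O(e^{-\tau}+\varepsilon)$. Furthermore,
$$\sum_{x,w} H^2(x,w)\psi(x)\psi(w)|\hat p(x)-\hat p(w)|^2=2\langle\psi,H^2\psi\rangle-2e^{-2\tau}\|p\|^2=O(\varepsilon s).$$
Since $e^{4\tau}\varepsilon\to0$, Cauchy–Schwarz and Proposition 4 let us replace $p(w)$ by $\psi(w)\hat p(x)$ in the first term, with error $o(1)$ for typical $x$.

Now $\langle h,p(x)\rangle=-\phi^2/2$. The same argument, with $g^{-1}h$ in place of $h$, handles $h^TZ_yh$. Put $B=e^{2\tau}H^2\psi^2$. For typical $x$, (7) becomes
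$$\frac{\phi^4B}{2\psi^2}=2\beta\phi^2-|X|^2+o(1).\tag{8}$$
Since $\psi^2\gtrsim\psi$ and $e^{2\tau}H^2\psi\ge\psi$, we have $B\gtrsim1$ on $S$.

*Step 3: the direction of $W=(p,X,B)$ has small energy.* We claim
$$\|W\|^2=O(s),\qquad \Big(\sum|W|\Big)^2=o(ns),\qquad \mathcal E(W)\le\sigma\|W\|^2+o(\sigma s).$$
It suffices to check each component. This is clear for $p$. For $B$, use $\|\psi^2\|^2=O(s)$, $\sum B=O(e^{2\tau}s)$ and the spectral theorem.

The map $X$ is supported on $S$ and equals $f(L/\sigma)X_0$, where
$$X_0(x)=\frac{T_{gx}-T_x}{\sigma},\qquad f(t)=e^{-\tau}\,\frac{e^{\tau(2-t)}-1}{2-t}.$$
Here $\sum X_0=0$, and $\|X_0\|^2=O(s)$ by (6). On $t\ge1$ we have $0<f\le1$, and $(t-1)f(t)^2\to0$ uniformly. The claim follows.

Apply (1) to $|W|$ in the identity
$$\mathcal E(W)=\mathcal E(|W|)+\tfrac12\sum Q(x,y)|W(x)||W(y)|\,|\hat W(x)-\hat W(y)|^2 .$$
This gives $\mathcal E^\circ(\hat W)=o(\sigma s)$. Likewise $\mathcal E^\circ(\hat p)=o(\sigma s)$.

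*Step 4: conclusion.* Equation (8) forces $\beta=O(1)$. For typical $x$ it gives
$$\psi=\frac{2\psi^3(2\beta\phi^2-|X|^2)}{\phi^4B}+o(1).$$
The fraction is homogeneous of degree zero in $W$. For each fixed $A$, it is a function of $\hat W$ with bounded Lipschitz constant on $S\cap\{|W|\le A\}$. Extend this function with the same Lipschitz constant, truncate it, and take $A$ large.

Thus $f=\psi$ and $f=1/\psi$ can each be approximated, to any fixed accuracy in mean square on $S$, by a bounded function $f'$ with $\mathcal E^\circ(f')=o(\sigma s)$. Pairing $Lp=\sigma p$ with $f'\hat p$ gives
$$\sum_S(\kappa-\sigma)\psi f'=o(\sigma s).$$
By (6) the same holds with $f$ in place of $f'$. The two choices of $f$ give the two assertions. ∎

## 5. One color dominates

Let $\rho(i)=\mathcal E_{M_i}(1_S)/s$, the probability that a random $i$-step from $S$ leaves $S$. By (1), $\rho(i)\gtrsim\sigma$.

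**Proposition 6.** There is a symmetric color $R$ with $\operatorname{col}(x,gx)=R$ for typical $x$. Also $\rho(R)=(1+o(1))\sigma$.

*Proof.* For $(x,w)$ of color $i$, coherence gives
$$(QA_i)(x,w)=\mathbb E_S\,(A_iA_i^T)(x',gx')/n_i\ge\rho(i),$$
where the average is over $x'\in S$.

Take $w=gx$. Every $z$ counted on the left has $|v_{z,gx}|=\phi(x)$. Hence
$$2\langle p(z)-p(x),h(x)\rangle=|v_{xz}|^2\gtrsim1 .$$
Fix $A$ and sum over the $x\in S$ with $\phi(x)\le A$. By Proposition 5, the terms with $z\in S$ contribute $o(\sigma s)$.

By (4), $\rho(i)=O(\mathcal E_{M_i}(p)/s)=O(\sigma\phi(x)^2)$. So the $x$ with $\phi(x)>A$ contribute only $O(\sigma s/A^2)$ to $\sum_S\rho(\operatorname{col}(x,gx))=\sum_S\kappa$.

For fixed $z$ we have $\operatorname{col}(z,gx)=\operatorname{col}(z,x)$. Let $A$ grow, and repeat the argument with $g^{-1}$. It follows that, apart from $Q$-weight $o(\sigma s)$, all pairs $x\in S$, $z\notin S$ satisfy
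$$\operatorname{col}(z,x)=\operatorname{col}(x,gx)=\operatorname{col}(gx,x).\tag{9}$$

Suppose a transposition-closed set $J$ of colors has weight $\alpha$ in $Q$, with $\alpha\gtrsim1$ and $1-\alpha\gtrsim1$. Let $N$ and $\kappa_J$ be the parts of $Q$ and $\kappa$ with colors in $J$, and put $L_J=\alpha I-N$.

The map $L_Ju/\sigma$ is coherent, has mean zero, and has norm $\gtrsim\|u\|$ by (1). So by (2), $Y=L_Jp/\sigma$ satisfies $|Y|\gtrsim1$ on $S$. It vanishes outside $S$. Since $0\preceq L_J\preceq L$ and these matrices commute, $\mathcal E(Y)=O(\sigma s)$.

Fix $\eta>0$ and put
$$\chi(x)=\max\Big(0,\ 1-\frac{|PT^N_xP|}{\eta\sigma}\Big).$$
Then $\kappa_J\psi^2\chi\le\eta\sigma$, and $\mathcal E(\chi)=O(\sigma s/\eta^2)$ by (6). Therefore
$$\sigma\sum\chi|Y|=\langle L_Jp,\chi\hat Y\rangle\le\sum_S\kappa_J\psi\chi+\sqrt{\mathcal E^\circ(p)\,\mathcal E^\circ(\chi\hat Y)}\le O(\eta\sigma s)+o(\sigma s).$$

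On the other hand, $|PT_x^NP|\le D_Np(x)$. By (6), (9) and Proposition 5, the sum of $D_Np(x)$ over the $x\in S$ with $\operatorname{col}(x,gx)\notin J$ is $o(\sigma s)$. So the left side is $\gtrsim\sigma s$, with a constant independent of $\eta$. This is a contradiction for small $\eta$.

Thus one pair of mutually transposed colors has weight $1-o(1)$. By (6) and (9), it is a single symmetric color, and it carries all but $o(\sigma s)$ of $\sum\kappa$. ∎

## 6. Pairs at distance two

Let $\Gamma$ be the graph of color $R$, and let $\lambda$ be the number of common neighbors of an edge. A *boundary edge* is an edge $xy$ with $x\in S$ and $y\notin S$. By (6), any $o(s)$ vertices of $S$ meet only an $o(1)$ fraction of the boundary edges.

Let $x\in S$ be typical. By Proposition 5, the sum of $|p(z)-p(x)|^2$ over its moved neighbors is $o(\sigma n_R)$. The term $z=gx$ is $\gtrsim1$, and so is the term of every moved common neighbor of $x$ and $gx$. Hence $\sigma n_R\to\infty$, and $x$ has $\lambda-o(\sigma n_R)$ fixed neighbors. Proposition 6 then gives
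$$\lambda=(1+o(1))\sigma n_R\to\infty .$$
From now on, **almost all** means all but $o(\lambda)$.

**Lemma 7.** For all but an $o(1)$ fraction of the boundary edges $xy$, only $o(\lambda)$ neighbors $x'$ of $y$ satisfy $|p(x')-p(x)|\le\psi(x)/2$.

*Proof.* Put $F(y)=\min(1,|PT_yP|/\sigma)$ outside $S$, and $F=0$ on $S$. Then $\sum F=O(s)$, and $\mathcal E(F)=O(\sigma s)$ by (6). The difference of the two sides of (1) is a positive semidefinite form, and its value at $1_S$ is $o(\sigma s)$. Cauchy–Schwarz for this form gives
$$\sum_{x\in S,\,y\notin S}Q(x,y)F(y)=o(\sigma s).$$
Each $x'$ in the statement contributes $\gtrsim1/n_R$ to $\hat p(x)^TT_y\hat p(x)$. ∎

**A second embedding.** Let $\Pi$ be the spectral projection of $L$ onto $(0,(1+\eta)\sigma]$. Since $\mathcal E(1_S)=(1+o(1))\sigma s$, we can let $\eta\to0$ so slowly that $\mathcal E(1_S-\Pi1_S)=o(\sigma s)$. Put $f=\Pi1_S/\sqrt{\varepsilon\rho(R)}$.

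The projection of $ff^T$ onto $\mathcal A$ is positive semidefinite, since it pairs nonnegatively with its own spectral projections. Let $\xi(x)$ be column $x$ of its square root. Then $\xi$ is coherent and $g$-equivariant, and $\Pi\xi=\xi$ because $\Pi$ is central. For $(x,y)$ of color $i$,
$$|\xi(x)-\xi(y)|^2=2\mathcal E_{M_i}(f)/n\gtrsim1.\tag{10}$$
The map $(g-1)\xi$ has squared norm $(2+o(1))s$, so its energy is at most $(2+o(1))\sigma s$. Boundary edges already contribute that much. Hence
$$\mathcal E^\circ\big((g-1)\xi\big)=o(\sigma s).\tag{11}$$

Let $\mathcal H$ be the Hilbert space of bounded sequences of vectors modulo null sequences. For $x,y$ at bounded distance in $\Gamma$, write $y-x\in\mathcal H$ for the class of $\xi(y)-\xi(x)$. By (10), **$y-x=0$ only if $y=x$**. Put $\delta(x,y)=\frac12|y-x|^2$, which depends only on the color. Exceptional sets below are sequences of finite sets, obtained from estimates such as (11) by Markov's inequality with a threshold tending slowly to zero.

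Colors $i$ at distance at most two satisfy $\mathcal E_{M_i}\le4\mathcal E_{M_R}$, so for them $\delta=\lim\rho(i)/\rho(R)$. Averaging over triangles with given colors shows that $\rho$ satisfies the triangle inequality.

The vectors $y-x$ with $y\sim x$ are the *roots at $x$*. They have squared norm 2. If $x$ has a fixed neighbor $x'$, then $gx-x=(g-1)(x-x')$. For such $x$,
$$gz-gx=z-x\quad\Longrightarrow\quad z-x\perp gx-x.\tag{12}$$

By (11), (12), Proposition 5 and Lemma 7, there is a *reference edge* $x_0y_0$, with $y_0=gx_0$, such that:

- **(R1)** Almost all moved neighbors $z$ of $x_0$ satisfy $gz-y_0=z-x_0\perp y_0-x_0$.
- **(R2)** The set $\ell$ of fixed neighbors of $x_0$ has size $\lambda-o(\lambda)$ and contains $o(\lambda^2)$ non-adjacent pairs.

By coherence, (R1) implies:

- **(E)** For every edge $xy$, almost all neighbors $z$ of $x$ have $z\sim y$ or $\delta(y,z)=2$.

Call $(y,z)$ *square* if it has distance two in $\Gamma$ and $\delta(y,z)=2$. Let $\nu(y,z)$ be the number of $y'\sim y$ with $\delta(y',z)=1$.

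**Lemma 8.** Let $(y,z)$ have distance two, color $i$, and $\mu$ common neighbors.

**(a)** $\lambda-\mu\gtrsim\lambda$.

**(b)** $\delta(y,z)\in\{1,2\}$. So distinct roots at a vertex have inner product 0 or 1.

**(c)** If $(y,z)$ is square, almost all $y'\sim y$ with $\delta(y',z)\ne3$ have $\operatorname{col}(y',z)=i$.

**(d)** If $(y,z)$ is square, every root $r$ at $y$ has $\langle r,z-y\rangle\in\{0,1,2\}$. The value 1 occurs $2\lambda+o(\lambda)$ times, and the value 2 occurs $\nu(y,z)\ge2$ times.

**(e)** For any edge $xy$, only $o(\lambda^2)$ neighbors $z$ of $x$ give a square pair with $\nu(y,z)\ge3$.

*Proof.* Choose a uniformly random path $y\sim x\sim z$ with $\operatorname{col}(y,z)=i$. Each of its three pairs is uniform in its color. Put
$$\pi=\lim\frac{\Pr[y,z\in S,\ x\notin S]}{\varepsilon\rho(R)},\qquad \pi'=\lim\frac{\Pr[x,z\in S,\ y\notin S]}{\varepsilon\rho(R)}\le1 .$$
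Splitting the event $\{y\notin S,\ z\in S\}$ according to $x$ gives $\delta(y,z)=1+\pi'-\pi$.

Call $y'\sim y$ *exceptional* if $\operatorname{col}(y',z)\ne i$ and $\delta(y',z)\ne\delta(y,z)+1$. By coherence, the fraction of exceptional neighbors is the probability that $gy$ is exceptional, given that $y$ is a typical point of $S$. If $z$ is fixed, $gy$ is not exceptional. By (11) and (12), paths inside $S$ contribute $o(\sigma)$. Hence
$$\text{at most }(\pi+o(1))\lambda\text{ neighbors are exceptional.}\tag{13}$$
For square pairs $\pi=0$, which proves (c).

(a) We may assume $\mu\gtrsim\lambda$. Up to probability $o(\varepsilon\sigma)$, a path counted by $\pi'$ has $|p(x)-p(z)|=o(1)$ and has $xy$ as in Lemma 7. A given pair $(y,z)$ has only $o(\lambda)=o(\mu)$ such midpoints. So $\pi'=0$, and $\pi=1-\delta(y,z)<1$. Common neighbors are exceptional, so (13) gives (a).

(b) Let $z\sim x_0$ be at distance two from $y_0$. We claim that
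$$w-x_0\perp z-x_0\quad\text{for almost all }w\in\ell.\tag{14}$$
By (E) and (a), this holds for $\gtrsim\lambda$ vertices $w\in\ell$, and almost all the others are adjacent to $z$. If there were $\gtrsim\lambda$ others, (R2) would give a clique containing five vertices $w_j$ adjacent to $z$ and five $w_j'$ of the first kind. Then $\sum(w_j-w_j')$ would have squared norm 10 and inner product 5 with $z-x_0$, contradicting Cauchy–Schwarz.

The triangle inequality now gives $1\le\delta(y_0,z)\le2$. If both inequalities were strict, almost all of $\ell$ would be exceptional while $\pi<1$, contradicting (13). Every color at distance two occurs as such a pair $(y_0,z)$, so (b) follows.

(d) Take $z_0\sim x_0$ with $\operatorname{col}(y_0,z_0)=i$. By (14) and (c), almost all common neighbors $z$ of $x_0$ and $z_0$ satisfy (R1) and have $\operatorname{col}(y_0,z)=i$. For such a $z$,
$$z-y_0=r_1+r_2,\qquad r_1=x_0-y_0,\quad r_2=gz-y_0,$$
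and $r_1,r_2$ are orthogonal roots at $y_0$. By (E), each $r_j$ has inner product 1 with $\lambda+o(\lambda)$ roots. By (14), only $o(\lambda)$ roots have inner product 1 with both. This proves (d) for one pair of color $i$, hence for all.

(e) It suffices to treat the reference edge and vertices $z$ as in (R1). If $\nu\ge3$, some root $w-y_0$ has inner product 1 with both $r_1$ and $r_2$. There are $o(\lambda^2)$ such pairs $(w,z)$ with $w\in\ell$, by (E) and (R2). There are $o(\lambda)$ other choices of $w$, each with $O(\lambda)$ choices of $z$. ∎

## 7. Exact local structure

Join two roots at $x$ if their inner product is 1. In the finite graphs, use the threshold $1/2$. The resulting graph is regular of degree $\lambda+o(\lambda)$. By Lemma 8(b), its bounded induced subgraphs have least eigenvalue $\ge-2$. By Lemma 8(a) and (E), no component is a cocktail-party graph. The two results quoted in Section 1 show that it is the line graph of a graph $B_x$. The degrees at the ends of an edge of $B_x$ sum to $\lambda+o(\lambda)$.

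We can identify the vertices of $B_x$ with orthonormal vectors of $\mathcal H$ so that **each root is the sum of its two ends**. For a vertex of unbounded degree, take the limit of the averages of a sequence of distinct roots on it. For any other vertex, subtract the opposite end from a root on it. In both cases the vector lies in the closed span of the roots, and has inner product 1 with the roots on that vertex and 0 with the rest. This determines it and gives orthonormality.

If $y=x+e+e'$ is a neighbor of $x$, then
$$-e,\,-e'\in B_y,\qquad \deg_y(-e')=\deg_x(e)+o(\lambda).\tag{15}$$
Indeed, by (E), almost all roots $e+e''$ at $x$ give roots $e''-e'$ at $y$. Apply this to both ends, one of which has degree $\gtrsim\lambda$, and compare degree sums.

**Lemma 9.** Every root has an end of degree $o(\lambda)$.

*Proof.* Suppose $e_1+e_2$ is a root at $y$, and $D=\deg_y(e_1)$ satisfies $D\gtrsim\lambda$ and $\lambda-D\gtrsim\lambda$. Degrees below are given up to $o(\lambda)$.

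Put $x=y+e_1+e_2$. There are $\gtrsim\lambda$ choices of $x_1=y+e_1+e_3$ adjacent to $x$ and $y$. Then $e_3-e_2$ is a root at $x$, and $\deg_x(e_3)=\lambda-D$. By (E) and Lemma 8(e), there are $\gtrsim\lambda^2$ choices of $(e_3,e_4)$ for which $z=x+e_3+e_4$ is adjacent to $x$ and $x_1$, and $(y,z)$ is square with $\nu=2$.

Fix such a choice. In $B_z$, the vertices $-e_2,-e_3,-e_4$ have degrees $D,D,\lambda-D$. By Lemma 8(d), $\gtrsim\lambda$ roots at $z$ avoid these vertices and have inner product 1 with $-e_1$. Each has an end $f$ with $\langle f,-e_1\rangle\ge1/2$, and there are at most four such $f$. One of them lies on $\gtrsim\lambda$ of these roots, and averaging shows that it equals $-e_1$.

By Lemma 8(c), there are therefore $\gtrsim\lambda$ vectors $e'$ for which
$$z'=z-e_1+e'=y+e'+e_2+e_3+e_4$$
has $\operatorname{col}(y,z')=\operatorname{col}(y,z)$. So $y$ and $z'$ have two common neighbors $w$. Since $e_2,e_3\in B_y$ and $-e'\in B_{z'}$, the coordinates of $w-y$ along $e',e_2,e_3,e_4$ are integers with sum 2. Hence $w-y$ is a sum of two of these vectors. It involves $e'$, since otherwise $\nu(y,z)\ge3$. Thus two of $e_2,e_3,e_4$ have $\gtrsim\lambda$ common neighbors in $B_y$.

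Varying $(e_3,e_4)$, we find $f\in B_y$ and $\gtrsim\lambda$ vertices $f'$ that each have $\gtrsim\lambda$ common neighbors with $f$. So some root $f+e'$ lies on $\gtrsim\lambda^2$ four-cycles $f,e',f',e''$. By (E), all but $o(\lambda^2)$ of these give $\nu(y+f+e',\,y+f'+e'')\ge3$. This contradicts Lemma 8(e). ∎

Every root at $x$ can now be written as $b-a$, where $-a\in B_x$ has degree $\lambda+o(\lambda)$ and $b\in B_x$ has degree $o(\lambda)$. Call $a$ a *tail* and $b$ a *head* at $x$. Put
$$H_x(a)=\{a\}\cup\{b:\ b-a\text{ is a root at }x\}.$$
The *line* $x-a+H_x(a)$ is a clique of $\Gamma$, by (E) and Lemma 8(a). If $y=x-a+b$ is another of its vertices, then $b$ is a tail at $y$, $a$ is a head at $y$, and $H_y(b)=H_x(a)$.

**Lemma 10.** Let $a\ne a'$ be tails at $x$, and put $A=H_x(a)$ and $C=H_x(a')$. Let $y=x-a+b$ with $b\in A\setminus\{a\}$. Then $a'$ is a tail at $y$, and one of the following holds.

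1. $A\cap C=\emptyset$ and $H_y(a')=C$.
2. $A\setminus\{a\}=C\setminus\{a'\}$ and $H_y(a')=(C\setminus\{b\})\cup\{a\}$.

Moreover, the color of $(x-a+b,\ x-a'+c)$ is the same for all distinct heads $b\in A$ and $c\in C$.

*Proof. Step 1: tails persist.* Take $c\in C\setminus\{a',b\}$ and $z=x-a'+c$, so $z-y=a+c-b-a'$. By Lemma 8(d), every vertex of $B_y$ has integer inner product with $z-y$: for a tail, take a limit along its line. The vertices $a$ and $-b$ have value 1, so at most two others have nonzero value. The count in Lemma 8(d) shows that exactly one further tail $f$ has $\langle f,a'-c\rangle=1$.

The only remaining vertex of $B_y$ that can have value 1 is $c^*=f+c-a'$. Since $\nu\ge2$, one of $c^*-b$, $a-f$ and $c^*-f$ is a root at $y$. One of these three cases occurs for $\gtrsim\lambda$ values of $c$.

- In the first case, $c^*\in A$ is a head at $x$. So $c^*=c$ and $f=a'$.
- In the second, there are only $o(\lambda)$ possible $f$. One of them serves infinitely many $c$, so $\langle f,a'\rangle=1$.
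- In the third, $c-a'$ is a root at $y$ for $\gtrsim\lambda$ values of $c$.

In each case $a'$ is a tail at $y$.

*Step 2: a counting identity.* Write $[e,f]=x-a-a'+e+f$, so that $x=[a,a']$, $y=[b,a']$ and $z=[a,c]$. For $w=[e,f]$ with tails $e,f$, put $\theta_w=1_{H_w(e)}+1_{H_w(f)}$. Step 1 applies to every square pair, and gives
$$\nu([e,f],[e',f'])=\theta_{[e,f]}(e')+\theta_{[e,f]}(f')$$
when the pair is square and $e,f,e',f'$ are orthonormal tails at the respective vertices.

By Lemma 8(c), moving one end of such a pair along one of its two lines preserves the color for almost all points of the line. It therefore preserves the color whenever the new pair is square. This proves the last assertion of the lemma.

Let $\nu$ be the common value of $\nu(y,z)$. Put $A'=H_z(a)$ and $C'=H_y(a')$, so that $\theta_y=1_A+1_{C'}$. Then $\nu=\theta_y(a)+\theta_y(c)$, and
$$\theta_y=\theta_y(a)\text{ on almost all of }A',\qquad \theta_y=\theta_y(c)\text{ on almost all of }C.\tag{16}$$
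The total mass of $\theta_y$ is $2\lambda+o(\lambda)$, so $\nu\ne3$.

*Step 3: if $A\cap C\ne\emptyset$, then $\nu=4$.* Suppose $\nu=2$. Take any $c\in A\cap C$ and any head $b\ne c$ in $A$. Then $\theta_y(a)=\theta_y(c)=1$. For almost all $a^*\in A'$, the pairs $(y,z)$, $(y,[a^*,c])$ and $(x,[a^*,c])$ have the same color. As $\theta_x(c)=2$, we get $\theta_x(a^*)=0$.

Thus $A'$ is almost disjoint from $A\cup C$. By (16), $A'$ almost equals $C'$, and then $A$ almost equals $C$. Since $b$ and $c$ were arbitrary, all the sets $H_{[a,c]}(a)$ and $H_{[b,a']}(a')$ with $b,c\in A\cap C$ are almost equal.

Take $b\in A\cap C$ and $e\in H_{[a,b]}(a)\cap H_{[b,a']}(a')$. Both sets equal $H_{[b,e]}(e)$. Hence $a\in C'$ and $\theta_y(a)=2$, a contradiction.

*Step 4.* If $A\cap C\ne\emptyset$, then $\nu=4$, so $c\in A\cap C'$ for all admissible $b,c$. By symmetry, $A\setminus\{a\}=C\setminus\{a'\}$. The same conclusion at $y$ gives $A\setminus\{b\}=C'\setminus\{a'\}$. This is case 2.

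If $A\cap C=\emptyset$, then $A\cap C'=\emptyset$, by the previous paragraph with $x$ and $y$ exchanged. So $\theta_y(a)=1$, and $\nu\ge2$ forces $c\in C'$. By symmetry $C=C'$. This is case 1. ∎

## 8. Proof of Theorem 1

**A covering.** Group the tails at $x$ that have the same heads, and add those heads to form a *block*. By Lemma 10, the blocks are disjoint. The roots at $x$ are exactly the vectors $b-a$ with $b$ a head and $a$ a tail in one block. Passing to $x-a+b$ preserves the blocks and exchanges the roles of $a$ and $b$.

Counting common neighbors shows that every block has size $m=\lambda+2$. Suppose the block of an edge $xy$ has $k$ tails. Exactly $(k-1)(m-k-1)$ neighbors of $x$ are at distance two from $y$ and have four common neighbors with it. Since $k=o(m)$, coherence shows that $k$ is constant. So is the number $d$ of blocks.

Fix a vertex $A_0\subset\Omega$ of $C(m,k,d)$. A *frame* $(x,\varphi)$ consists of a vertex $x$ and a block-preserving bijection $\varphi$ from $\Omega$ to the heads and tails at $x$ that takes $A_0$ to the tails. A transposition $t\in S_m^d$ acts on frames by
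$$(x,\varphi)\,t=\Big(x+\sum_{j\in A_0}\big(\varphi(tj)-\varphi(j)\big),\ \varphi\circ t\Big).$$
In the finite graphs, this means matching each vector with the nearest head or tail at the new vertex.

The group $S_m^d$ is presented on its transpositions by relations of length at most four. These relations hold in $\mathcal H$, so by (10) they hold exactly in ultrafilter-many terms. Thus $S_m^d$ acts on frames.

The stabilizer of $A_0$ is generated by transpositions that do not change the vertex. Fix a frame, and send $wA_0$ to the vertex of its image under $w\in S_m^d$. This defines a map $\operatorname{pr}:C(m,k,d)\to\Gamma$ that is bijective on neighborhoods. Since $\Gamma$ is connected, it is a covering.

**The covering is an isomorphism.** Suppose a coherent map has the form $F(\operatorname{pr}A)=\sum_{a\in A}e_a$. All edges have the same length, so the $e_a$ in each block form a regular simplex of one fixed size. By the last assertion of Lemma 10, $\langle e_b-e_{b'},e_c-e_{c'}\rangle=0$ whenever $b,b'$ lie in one block and $c,c'$ in another. Hence
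$$|F(\operatorname{pr}A)-F(\operatorname{pr}B)|^2=\text{const}\cdot|A\setminus B|.\tag{17}$$

The nonzero Laplacian eigenvalues of $C(m,k,d)$ are $m$ and numbers at least $2m-2$. The $m$-eigenspace is spanned by the centered indicators of $\{A:a\in A\}$. By (1), $\Gamma$ has a nonzero Laplacian eigenvalue at most $n_R\rho(R)/(1-\varepsilon)=(1+o(1))m$. It lifts to the cover, so it equals $m$. Applying (17) to its eigenmap shows that $\operatorname{pr}$ is injective. Thus $\Gamma=C(m,k,d)$.

Let $\Pi_1\in\mathcal A$ project onto this eigenspace. Applying (17) to positive semidefinite elements shows that
$$\text{every symmetric element of }\Pi_1\mathcal A\Pi_1\text{ is a multiple of }\Pi_1.\tag{18}$$

**The rest of (a).** View the unordered type of a pair at distance $r$ as a partition of $r$. Moving one end a step closer deletes a cell of the partition, and every possible deletion occurs. For $r\ge3$, the set of these deletions determines the partition. For $r=2$, the two types have respectively two and four common neighbors. By induction, the color determines the unordered type.

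We have $\operatorname{Aut}\Gamma=S_m\wr S_d$, and an element that permutes the blocks nontrivially fixes at most $n/m$ vertices. So $g\in S_m^d$. Let $g$ move $q$ points of $\Omega$. Proposition 4 for $M_R$, together with (17), gives
$$nq\,\frac{k(m-k)}{m(m-1)}=\sum_x|gx\setminus x|=O(s).$$
Hence $q=O(\varepsilon m/k)$.

**Proof of (b).** Assume $\varepsilon kd\to0$. Fix a non-diagonal color $i$, and let $(y,z)$ be a random pair of that color. The indicator of a point of $\Omega$ has mean $k/m$, and the indicators of distinct points have covariance at most $k^2/m^2$ in absolute value. By (18), the expected number of pairs of distinct moved points $a\in y$, $a'\in z$ is therefore at most $2(qk/m)^2=O(\varepsilon^2)$.

Call $y'\sim y$ *bad* if $y$ and $y'$ are equidistant from $z$ but $\operatorname{col}(y',z)\ne i$. Suppose $gy=y-a+b$ is bad. Then $z$ is moved and contains both or neither of $a,b$. So $z$ contains a moved point other than $a$. Given $gy\sim y$, this has probability $O(\varepsilon)$. By coherence, every pair of color $i$ has $O(\varepsilon n_R)=O(\varepsilon kdm)=o(m)$ bad neighbors.

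For $a\in y\setminus z$, consider the vertices $y-a+b$ with $b\notin(y-a)\cup z$ in the block of $a$. They form a clique of at least $m-2k$ vertices equidistant from $z$. Each has the same color to $z$ as all but $o(m)$ of the others, so they all have the same color. The same holds with $y$ and $z$ exchanged. These moves connect all pairs with a given intersection. Hence $\operatorname{col}(y,z)=\chi(y\cap z)$ for some function $\chi$.

Finally, let $I=y\cap z$, and take $a\in z\setminus y$ and $b\notin y\cup z$ in one block. The pairs $(y,z)$ and $(y,z-a+b)$ have the same color. Comparing the colors at the neighbors of $y$ that are one step closer gives $\chi(I\cup\{a\})=\chi(I\cup\{b\})$. So the type determines the color. ∎

## 9. Proof of Corollary 2

**1.** Apply Theorem 1, noting that $kd<r$ and $kd\le\log_2n$.

**2.** By Wielandt's theorem, as stated in [PS], minimal degree at least $\alpha n$ implies thickness at most $(3/\alpha)\log_2n$.

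**4.** In a sandwich, the disjoint pairs form one color, of valency at least $(1-dk^2/m)n$. By Theorem 1(a), $dk^2/m\le K\varepsilon kd$. So if $\varepsilon<\gamma$, then $\varepsilon kd\ge\min(\gamma,(1-\delta)/K)$.

For the other two parts, take a sequence of counterexamples with $\varepsilon\to0$, and use the notation of Section 8.

**3.** Let $X$ be the distance-regular graph, and let its edges have $\Gamma$-distance $r$. If $r=1$, then $X=\Gamma$. Distance-regularity then forces $k=1$ or $d=1$.

Suppose $r\ge2$. Since $\mathcal A$ is commutative, (18) shows that the random walk on $X$ acts on the range of $\Pi_1$ by the scalar $\vartheta=1-rm/n_R$. Take $y$ containing exactly one moved point, so that $gy\sim y$ in $\Gamma$. A random $X$-neighbor of $y$ contains on average $\vartheta+(1-\vartheta)qk/m$ moved points. So it is fixed with probability at least $(1-o(1))rm/n_R$.

By double counting, $\Gamma$ induces on each $X$-neighborhood a regular graph of degree at least $(1-o(1))rm$. Cliques of $\Gamma$ have at most $m$ vertices, so the neighborhood contains pairs at $\Gamma$-distances one and two. Its pairs have at most two colors, one of which is $X$. Hence $r=2$, and all its pairs have $\Gamma$-distance at most two.

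The mean $\Gamma$-distance between two independent $X$-neighbors of a vertex is $r(1+\vartheta)$. So $\vartheta\le0$, which gives $kd=2$. Theorem 1(b) now shows that the rank is 3, contradicting diameter at least 3.

**5.** Apply Theorem 1 to the orbitals of $G$. Then $G\le S_m\wr S_d$ is arc-transitive on $\Gamma$. So it is transitive on blocks, and a block stabilizer induces a 2-transitive group on its block. For some block, this group contains a non-identity element moving $o(m)$ points. Bochert's theorem says that a 2-transitive group of degree $m$ not containing $A_m$ has minimal degree at least $m/4-1$ (see [K1]). So the induced group contains $A_m$.

The normal subgroup $G\cap S_m^d$ contains $g$, so its derived group projects onto every factor $A_m$. By Scott's lemma, a subdirect product of nonabelian simple groups is a product of diagonal subgroups. As $m>6$, a diagonal involving several blocks identifies them by bijections, and $G$ preserves these identifications. The number of identified pairs of points inside a vertex would then be a nonconstant $G$-invariant function on $V$. This is impossible, so $A_m^d\le G$. ∎
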